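# Convergence to pulsating fronts for bistable and ignition equations in periodic media, in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local large-time profile of invading solutions of bistable and ignition reaction–diffusion–advection equations in periodic media. For compactly supported data, the solution converges to a pulsating front in every direction in which the Wulff shape is differentiable. This answers a question of Guo, Hamel and Rossi under their exact hypotheses. At a corner of the Wulff shape, every nontrivial limit is a possibly curved wave that travels with the velocity of the corner. We also treat unbounded supports, and prove the bistable and ignition cases of a De Giorgi type conjecture of Hamel and Rossi. The proof develops the idea of Du and Matano of using a time-shifted expanding solution as a barrier.

## 1. Introduction

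### 1.1 Setting

We study
$$u_t=\mathcal Lu+f(x,u),\qquad \mathcal L=\operatorname{div}(A(x)\nabla)+q(x)\cdot\nabla,\qquad x\in\mathbb R^N, \tag{1.1}$$
with measurable data $0\le u_0\le1$, under the hypotheses of [GHR1].

The coefficients are $\mathbb Z^N$-periodic. The matrix $A\in C^{1,\alpha}$ is symmetric and positive definite. The field $q\in C^1$ is divergence free and has mean zero. The functions $f$ and $f_u$ belong to $C^{0,\alpha}(\mathbb R^N\times[0,1])$, and $f(x,0)=f(x,1)=0$. In addition:

**(H1)** For some $\delta\in(0,1/2)$, each $f(x,\cdot)$ is nonincreasing on $[0,\delta]$ and decreasing on $[1-\delta,1]$.

**(H2)** For each $e\in\mathbb S^{N-1}$ there is a *pulsating front* with speed $c(e)>0$. This is an entire solution $\Phi_e(x,x\cdot e-c(e)t)$ with values in $(0,1)$, where $\Phi_e$ is periodic in its first variable, and $\Phi_e(\cdot,-\infty)=1$, $\Phi_e(\cdot,+\infty)=0$ uniformly.

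Put
$$H(p)=|p|\,c(p/|p|),\qquad H(0)=0,\qquad \Sigma=\{H=1\}=\{e/c(e):e\in\mathbb S^{N-1}\}.$$
For $p=e/c(e)$, let $\phi_p(t,x)$ be the front in direction $e$ with $\phi_p(0,0)=1/2$. It satisfies
$$\phi_p(t+p\cdot k,x+k)=\phi_p(t,x)\qquad(k\in\mathbb Z^N), \tag{1.2}$$
and it tends to $0$ and $1$ as $t-p\cdot x\to-\infty$ and $+\infty$, respectively.

The *Wulff shape* is $W=\{\gamma<1\}$, where $\gamma(x)=\max_{p\in\Sigma}p\cdot x$. For $z\in\partial W$ let
$$\Sigma(z)=\{p\in\Sigma:p\cdot z=1\},\qquad \gamma_z(y)=\max_{p\in\Sigma(z)}p\cdot y=\lim_{s\to\infty}[\gamma(y+sz)-s].$$
We call $z$ *regular* if $\partial W$ is differentiable at $z$, or equivalently if $\Sigma(z)$ is a single point. The function $H$ is convex exactly when $\partial(\operatorname{conv}\Sigma)\subset\Sigma$. This holds if every $z$ is regular. Corners of $W$ and nonconvex $H$ do occur [DG, GR, GHR2].

A solution is *invading* if $u(t,\cdot)\to1$ locally uniformly as $t\to\infty$. A *profile* of $u$ is a locally uniform limit
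$$w(t,x)=\lim_{n\to\infty} u(t_n+t,k_n+x),\qquad t_n\to\infty,\quad k_n\in\mathbb Z^N. \tag{1.3}$$
It is *nontrivial* if $w\not\equiv0$ and $w\not\equiv1$. It has *direction* $z\in\partial W$ if $|k_n|\to\infty$ and $k_n/\gamma(k_n)\to z$. The limit set $\Omega(u)$ of [GHR1, HR1] consists of the functions $w(0,\cdot+y)$, where $w$ is a profile and $y\in\mathbb R^N$.

### 1.2 What was known

Let $u$ be invading, with compactly supported datum. For homogeneous equations, its convergence to planar fronts is classical [J, U]. Du and Matano [DM] proved convergence to propagating terraces for homogeneous multistable equations. These proofs use rotations or reflections.

In periodic media, Rossi [R1] proved that the invaded region is $tW+o(t)$. The best result on profiles for $N\ge2$ is due to Guo, Hamel and Rossi [GHR1]: each front $\phi_p$ with $p\in\Sigma(z)$ appears in direction $z$ along *some* sequence $(t_n,k_n)$. They asked whether
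$$\Omega(u)=\{\phi_p(t,\cdot+y):p\in\Sigma,\ t\in\mathbb R,\ y\in\mathbb R^N\}\cup\{0,1\} \tag{1.4}$$
when $\partial W$ is everywhere differentiable. Rossi's 2026 survey [R2] calls convergence to fronts in periodic media a fundamental open problem. It records that, in such media, (1.4) was known only for $N=1$.

For unbounded supports, spreading sets were determined in [GHR2]. For the homogeneous Fisher–KPP equation, Hamel and Rossi [HR1] proved that solutions become locally planar when the support is convex or satisfies (1.6) below. They conjectured that this extends to other reactions [HR1, HR2].

### 1.3 Results

**Theorem 1.** *Let $u$ be an invading solution of (1.1) with compactly supported datum.*

*(a) If $z\in\partial W$ is regular and $\Sigma(z)=\{p\}$, the nontrivial profiles in direction $z$ are exactly the time shifts of $\phi_p$.*

*(b) For every $z\in\partial W$, each nontrivial profile in direction $z$ satisfies*
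$$w(t,x)\le w(t+s,x+k)\qquad\text{for all }k\in\mathbb Z^N,\ s\ge\gamma_z(k). \tag{1.5}$$
*Moreover $w(t,x)=\Psi(x,x-tz)$, where $\Psi$ is Lipschitz and periodic in its first variable.*

*(c) If $\partial W$ is everywhere differentiable, then (1.4) holds. Furthermore, there is a function $\tau(x)=o(|x|)$ such that*
$$\lim_{t\to\infty}\ \sup_{x\ne0}\big|u(t,x)-\phi_{\nabla\gamma(x)}(t-\tau(x),x)\big|=0.$$

*(d) If $H$ is not convex, some nontrivial profile is not a pulsating front.*

Call $u$ *admissible* with respect to a nonempty closed set $U$ if $u_0=0$ outside $U$ and $u(t,\cdot)\to1$ uniformly on $U$. The solutions in Theorem 1 are admissible, with $U$ a ball.

**Theorem 2 (bounded transition time).** *If $u$ is admissible, there are a function $T$ and constants $K,C,a>0$ such that $|T(x)-T(y)|\le K(1+|x-y|)$ and*
$$u(t,x)\le Ce^{a(t-T(x))},\qquad u(t,x)\to1\ \text{ uniformly as }t-T(x)\to+\infty.$$

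This holds in every dimension. For nonperiodic ignition media, Zlatoš [Z] showed that the related property of bounded width holds for $N\le3$ and can fail for $N\ge4$.

**Theorem 3.** *Suppose that $H$ is convex and $u$ is admissible. Let $w$ be a nontrivial profile (1.3). Let $y_n\in U$ attain $R_n=\min_{y\in U}\gamma(k_n-y)$, and pass to a subsequence along which $(k_n-y_n)/R_n\to z\in\partial W$. Assume one of the following:*

*(i) $U$ is convex;*

*(ii) every sequence $y_n'\in U$ with $\gamma(k_n-y_n')/R_n\to1$ satisfies $|y_n'-y_n|=o(R_n)$.*

*Then $w$ satisfies the conclusions of Theorem 1(b). If $\Sigma(z)=\{p\}$, then $w$ is a time shift of $\phi_p$.*

**Corollary 4.** *Consider $u_t=\Delta u+f(u)$, where $f\in C^{1,\alpha}$ satisfies (H1) and is either of ignition type or bistable with $\int_0^1f>0$. Let $\varphi$ be its travelling front profile. Let $u_0=\mathbf 1_U$, where $U\neq\emptyset$ is at finite Hausdorff distance from $\{x\in U:\operatorname{dist}(x,\partial U)\ge\rho\}$, with $\rho$ as in (F2) below. Suppose that*
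$$\limsup_{\operatorname{dist}(x,U)\to\infty}\ \sup_{\xi,y}\ \frac{x-\xi}{|x-\xi|}\cdot\frac{y-\xi}{|y-\xi|}\le0, \tag{1.6}$$
*where $\xi$ ranges over the points of $\overline U$ nearest to $x$, and $y$ over $U\setminus\{\xi\}$. Then every element of $\Omega(u)$ is $0$, $1$, or of the form $\varphi(x\cdot e+s)$.*

This proves the Hamel–Rossi conjecture for these reactions; other reactions are not covered. We do not determine the finer size of $\tau$, and we do not classify the curved waves at corners.

### 1.4 The idea

Du and Matano apply the Fife–McLeod correction [FM] to an expanding solution $V$, instead of to a travelling wave. Their supersolution is
$$V(|x|,t+t_0+1-e^{-\beta t})+\sigma\beta e^{-\beta t}.$$
Since $V$ already contains all curvature effects, none of them has to be computed. A Liouville theorem then identifies the local limits.

In a periodic medium there is no radial $V$. We use $u$ itself as the barrier, and let the time shift depend slowly on $(t,x)$. The aim is to compare $u(t,x)$ with $u((1-\lambda)t,(1-\lambda)x)$, with the spatial dilation replaced by lattice translations.

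At a first contact point, optimality of the translation forces $u$ to look like some front $\phi_p$. The dilation then acts as the time shift $-\lambda(t-p\cdot x)$, *with the same $p$*. Since $t-p\cdot x$ is bounded on the transition zone of $\phi_p$, the error does not accumulate in time.

The result is an approximate scale invariance of $T$ (Proposition 5.1). Together with subadditivity, it determines the slope of every profile in a regular direction.

## 2. Preliminaries

We use three published facts.

**(F1)** [GHR1, Proposition 2.2]. In each direction the speed is unique and the front is unique up to time shifts. One has $\partial_t\phi_p>0$, and $\phi_p\le Ce^{a(t-p\cdot x)}$ for some $a,C>0$. The maps $e\mapsto c(e)$ and $e\mapsto\Phi_e\in L^\infty$ are continuous, with our normalization.

**(F2)** [GHR1, Proposition 2.3]. There are $a_0\in(0,1)$ and $\rho>0$ such that the solution with datum $a_0\mathbf 1_{B_\rho}$ is invading.

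**(F3)** [R1], as stated in [GHR1, §1.2]. If $u$ is invading and has compactly supported datum, then $u(t,tx)\to1$ locally uniformly in $W$, and $u(t,tx)\to0$ locally uniformly outside $\overline W$.

Solutions of (1.1) always take values in $[0,1]$. We pass to subsequences without relabelling, and $\lfloor x\rfloor\in\mathbb Z^N$ is the coordinatewise integer part. Two ordered entire solutions that touch are identical, by the strong maximum principle and forward uniqueness.

Apply Schauder estimates to a solution $v$ and to $v_t$. They bound $v_t$, $\nabla v$ and $v_{tt}$ after one unit of time. Since $v\ge0$, Taylor's formula then gives, after two units of time,
$$|v_t|\le C\sqrt v. \tag{2.1}$$

A Borel function $h$ is *coarsely $K$-Lipschitz* if $|h(x)-h(y)|\le K(1+|x-y|)$.

**Lemma 2.1 (barriers).** *For each $K$ there are $\mu_K,C_K>0$ with the following property. For each coarsely $K$-Lipschitz $h$ there is $\tilde h\in C^2$ such that $|\tilde h-h|+|\nabla\tilde h|\le C_K$ and, for $0<\mu\le\mu_K$,*
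$$b=e^{\mu(t-\tilde h(x))}\quad\text{satisfies}\quad b_t-\mathcal Lb\ge\tfrac\mu2b.$$
*If $h$ is linear, $\tilde h-h$ is periodic.*

*Proof.* Each $\mathcal Lx_i$ is periodic with mean zero, and the periodic kernel of $\mathcal L^*$ consists of constants. So there is a $C^2$ map $X$ with $\mathcal LX=0$ and $X(x)-x$ periodic.

Mollify $h$ with an even kernel at scale $R\ge1$. The result $h_R$ satisfies $|h_R-h|\le CKR$, $|\nabla h_R|\le CK$ and $|D^2h_R|\le CK/R$. Put $\tilde h=h_R\circ X$. Then $|\mathcal L\tilde h|\le CK/R$, and
$$b_t-\mathcal Lb=\mu b\,\big(1+\mathcal L\tilde h-\mu A\nabla\tilde h\cdot\nabla\tilde h\big).$$
Choose $R$ large and $\mu_K$ small. ∎

**Lemma 2.2 (comparison).** *Let $w_1,w_2$ be solutions on $(-\infty,t_0]\times\mathbb R^N$, with $w_1\le Ce^{a(t+K|x|)}$ for some $a>0$. Suppose that wherever $w_1>w_2$, either $w_1\le\delta$ or $w_2\ge1-\delta$. Then $w_1\le w_2$.*

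*Proof.* By (H1), $Z=(w_1-w_2)^+$ is a subsolution for $\partial_t-\mathcal L$. Let $b$ be the barrier for $h=-K|x|$, with $\mu\le\min(a,\mu_K)$. Since $Z\le\min(1,w_1)$, we have $Z\le Cb$. Comparison from time $-S$ gives $Z\le Ce^{-\mu(t+S)/2}b$. Let $S\to\infty$. ∎

The next lemma is a form of the sliding method; compare [BH].

**Lemma 2.3 (sliding).** *Let $w_1\not\equiv0$ and $w_2$ be entire solutions, and let $h$ be coarsely Lipschitz. Suppose that $w_1\le Ce^{a(t-h(x))}$ with $a>0$, that $w_2\to1$ uniformly as $t-h(x)\to\infty$, and that $w_2\to0$ pointwise as $t\to-\infty$.*

*Then there is $\sigma\in\mathbb R$ with two properties. First, $w_1\le w_2(\cdot+s,\cdot)$ for all $s\ge\sigma$. Second, for some $(t_j,k_j)\in\mathbb R\times\mathbb Z^N$, the functions*
$$w_1(t_j+\cdot,k_j+\cdot)\quad\text{and}\quad w_2(t_j+\sigma+\cdot,k_j+\cdot)$$
*have a common limit $\bar w$, with $\bar w(0,\xi)\in[\delta,1-\delta]$ for some $\xi$.*

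*Proof.* By Lemma 2.2, the ordering $w_1\le w_2(\cdot+s,\cdot)$ holds for all large $s$. It fails for very negative $s$. Let $\sigma$ be the least number such that it holds for all $s\ge\sigma$, and take $s_j\uparrow\sigma$ for which it fails.

By Lemma 2.2 there are points $(t_j,x_j)$ at which
$$w_1>w_2(\cdot+s_j,\cdot),\qquad w_1>\delta,\qquad w_2(\cdot+s_j,\cdot)<1-\delta.$$
Take $k_j=\lfloor x_j\rfloor$ and $\xi=\lim(x_j-k_j)$. The two limits are ordered and touch at $(0,\xi)$, so they coincide. ∎

Statements close to the next lemma appear in [R1, GHR2].

**Lemma 2.4.** *Let $w$ be an entire solution and $p\in\mathbb R^N$.*

*(a) If $w\not\equiv1$ and $w\to1$ uniformly as $t-p\cdot x\to\infty$, then $H(p)\le1$.*

*(b) If $w\not\equiv0$ and $w\le Ce^{a(t-p\cdot x)}$ with $a>0$, then $H(p)\ge1$. If in addition $H(p)=1$, then $\sup w=1$.*

*Proof.* For $p\ne0$ put $p'=p/H(p)\in\Sigma$.

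(a) Suppose $H(p)>1$ and fix $s$. On the set where $\phi_{p'}(t+s,x)>\delta$ we have $t-p\cdot x\ge(1-H(p))t-C_s$. So $w\ge1-\delta$ on that set when $t$ is very negative. Lemma 2.2 and forward comparison give $\phi_{p'}(\cdot+s,\cdot)\le w$. Letting $s\to\infty$ gives $w\equiv1$, a contradiction.

(b) If $p=0$, Lemma 2.2 with $w_2=0$ and $t_0$ very negative gives $w\equiv0$.

Suppose $0<H(p)<1$. On $\{w>\delta\}$ we have $t-p'\cdot x\ge(1-1/H(p))t-C$. As in (a), $w\le\phi_{p'}(\cdot+s,\cdot)$ for every $s$, so again $w\equiv0$.

If $H(p)=1$, apply Lemma 2.3 to $w$ and $\phi_p$. By (1.2), $\bar w$ is a time shift of $\phi_p$. Hence $\sup w=1$. ∎

## 3. The arrival time: proof of Theorem 2

Let $u$ be admissible. By Harnack's inequality for $1-u$, there is $\eta\in(0,\delta)$ such that $u(t,x)\ge1-\eta$ with $t\ge2$ implies $u(t-1,\cdot)\ge a_0$ on $B_\rho(\lfloor x\rfloor)$. Define
$$T(x)=\inf\{t\ge2:u(t,x)\ge1-\eta\},\qquad T_-(x)=\inf\{t\ge2:u(t,x)\ge\delta\}.$$
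These functions are lower semicontinuous, $T_-\le T$, and $T$ is bounded on $U$.

Compare $u$ with a translate of the solution in (F2), and use (F3). For each $\varepsilon>0$ we obtain $C_\varepsilon$ such that
$$u(t,y)\ge1-\varepsilon\quad\text{if }\ t\ge T(x)+\gamma(y-x)+\varepsilon|y-x|+C_\varepsilon, \tag{3.1}$$
$$T(y)\le T(x)+\gamma(y-x)+\varepsilon|y-x|+C_\varepsilon. \tag{3.2}$$
So $T$ is finite. We fix $K$ such that $T$ is coarsely $K$-Lipschitz and $|p|\le K$ on $\Sigma$. We put
$$\mu=\mu_K/4,\qquad g_n(y)=2K\sqrt{n^2+|y|^2}.$$
Note that $|\nabla g_n|\le2K$ and $|D^2g_n|\le C/n$.

Since $f(x,u)\le Cu$, the barrier for $h=\operatorname{dist}(\cdot,U)$ gives $u\le Ce^{Ct-\mu_1\operatorname{dist}(x,U)}$. Together with (3.2), this yields
$$\operatorname{dist}(x,U)\le CT_-(x),\qquad T(x)\le CT_-(x). \tag{3.3}$$

**Lemma 3.1.** *If $h\le T_-$ is coarsely $K'$-Lipschitz, then $u\le Ce^{\mu_{K'}(t-h(x))}$, where $C$ depends on $K'$ but not on $h$.*

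*Proof.* Let $b$ be the barrier for $h$ with exponent $\mu_{K'}$. Since $h\le T\le C$ on $U$, we have $u_0\le Cb(0,\cdot)$. Hence $u\le C'b$ for $t\le2$. Enlarge $C'$ so that $C'b\ge1$ where $t\ge h(x)$.

If $t\ge2$ and $u>C'b$, then $t<T_-(x)$, so $u<\delta$ and $f(x,u)\le0$. Thus $(u-C'b)^+$ is a bounded subsolution for $\partial_t-\mathcal L$ that vanishes at $t=2$. It therefore vanishes for all $t\ge2$. ∎

*Proof of Theorem 2.* It suffices to show that $T-T_-$ is bounded. Indeed, Lemma 3.1 with $h=T-C$, together with (3.1), then gives
$$u\le Ce^{4\mu(t-T(x))},\qquad u\to1\ \text{ uniformly as }t-T(x)\to\infty. \tag{3.4}$$
We double the variables, as in the theory of viscosity solutions [CL].

Suppose that $T(a_n)-T_-(a_n)\ge n^2$ for some points $a_n$. Choose $0<\varepsilon_n\to0$ with $\varepsilon_nT_-(a_n)^2\le1$. Put $\chi_n(t)=t+\varepsilon_n(t^+)^2$ and
$$F_n(x,y)=T(y)-\chi_n(T_-(x))-g_n(y-x).$$
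Then $F_n(x,y)\le T(x)+K-\chi_n(T_-(x))$, so $F_n$ is bounded above by (3.3). Also $F_n(a_n,a_n)\to\infty$.

Choose $(x_n,y_n)$ with $F_n(x_n,y_n)\ge\sup F_n-1$. Then $T(x_n)-T_-(x_n)\to\infty$ and $T(y_n)\to\infty$. By (3.3), $T_-(x_n)\to\infty$. In particular, $u(T(y_n),y_n)=1-\eta$ and $u(T_-(x_n),x_n)=\delta$. Let $p=\lim\nabla g_n(y_n-x_n)$.

Varying $y$ gives $T(y_n+y)\le T(y_n)+p\cdot y+1+o(1)$, locally uniformly in $y$. By (3.1), the profile along $(T(y_n),\lfloor y_n\rfloor)$ satisfies the hypotheses of Lemma 2.4(a). Hence $H(p)\le1$.

Varying $x$ gives
$$T_-(x)\ge h_n(x):=\chi_n^{-1}\big(\chi_n(T_-(x_n))+g_n(y_n-x_n)-g_n(y_n-x)-1\big).$$
The derivative of $\chi_n^{-1}$ lies in $(0,1]$ and is $2\varepsilon_n$-Lipschitz. So $h_n$ is $2K$-Lipschitz, $|h_n(x_n)-T_-(x_n)|\le1$, and
$$h_n(x_n+x)-h_n(x_n)\to\kappa\,p\cdot x\qquad\text{for some }\kappa\in[0,1].$$
By Lemma 3.1, the profile $w\not\equiv0$ along $(T_-(x_n),\lfloor x_n\rfloor)$ satisfies $w\le Ce^{\mu_{2K}(t-\kappa p\cdot x)}$. Lemma 2.4(b) gives $H(\kappa p)\ge1$.

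Therefore $H(\kappa p)=1$, and so $\sup w=1$. Thus $u>1-\eta$ at points within bounded distance of $(T_-(x_n),x_n)$. By (3.2), $T(x_n)-T_-(x_n)$ is bounded, a contradiction. ∎

## 4. Slowly varying time shifts

From now on, $b_h$ denotes the barrier of Lemma 2.1 with exponent $\mu=\mu_K/4$. We write $b_p$ when $h(x)=p\cdot x$. If $0\le v\le1$ and $v\le Ce^{4\mu(t-h)}$, then
$$\sqrt v\le Ce^{-\mu|t-h(x)|}\,b_h. \tag{4.1}$$

**Lemma 4.1 (no contact in the tails).** *Let $h$ be coarsely $K$-Lipschitz, and let $v$ be a solution with $v\le Ce^{4\mu(t-h)}$. Let $v$ and the solutions $v_n$ be defined for $t>t_n-4$. Put $\mathcal C_n=[t_n-1,t_n]\times\overline B_1(x_n)$. Let $0<\nu_n\to0$, and let $|\ell_n|\le C\nu_n$ on $\mathcal C_n$. Suppose that*
$$v_n(t+\ell_n(t,x),x)\ge v-(1+o(1))\nu_nb_h\ \text{ on }\mathcal C_n,\qquad v_n=v-\nu_nb_h\ \text{ at }(t_n,x_n).$$
*Then neither of the following can occur:*

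*(i) $t_n-h(x_n)\to-\infty$;*

*(ii) $t_n-h(x_n)\to+\infty$ and $v_n\ge1-\delta$ on $\mathcal C_n$.*

*Proof.* Assume (i) or (ii). By (2.1), $\sqrt{v_n}$ is uniformly Lipschitz in $t$. So $0\le a\le v_n(t+\ell,x)$ implies $v_n(t,x)\ge a-C|\ell|\sqrt a$. Take for $a$ the positive part of the assumed lower bound. With (4.1) this gives
$$Z_n:=\frac{v-v_n}{\nu_n}\le(1+o(1))b_h+C\sqrt v\le(1+o(1))b_h\quad\text{on }\mathcal C_n.$$
Where $Z_n>0$, the values $v,v_n$ both lie in $[0,\delta]$ in case (i), and both lie in $[1-\delta,1]$ in case (ii). So $Z_n^+$ is a subsolution for $\partial_t-\mathcal L$ on $\mathcal C_n$.

On $\mathcal C_n$, the function $b_h$ is uniformly comparable to $b_h(t_n,x_n)$. Hence, for a small $\varepsilon>0$ independent of $n$,
$$b_h+\varepsilon\, b_h(t_n,x_n)\big(t_n-t+|x-x_n|^2-\tfrac12\big)$$
is a positive supersolution on $\mathcal C_n$. For large $n$ it exceeds $Z_n$ on the parabolic boundary. Therefore $Z_n<b_h$ at $(t_n,x_n)$, a contradiction. ∎

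Fix an entire solution $w$ and a point $\xi$. For a function $G(t,x)$ of at most exponential growth in $x$, let $P_S[G]=Z(0,\xi)$, where
$$Z_t=\mathcal LZ+f_u(x,w)Z\quad(t>-S),\qquad Z(-S,\cdot)=G(-S,\cdot).$$
The functional $P_S$ is linear and order preserving, and $P_S[w_t]=w_t(0,\xi)$.

**Lemma 4.2 (linearization).** *Let $u_n,v_n$ be solutions that both converge locally uniformly to $w$. Let $\nu_n>0$, $\xi_n\to\xi$ and $E_n=(v_n-u_n)/\nu_n$. Suppose that at time $-S$ we have $E_n\ge G_n$, where $|G_n|\le Ce^{C|x|}$ and $G_n\to G$ locally uniformly. Then $\liminf E_n(0,\xi_n)\ge P_S[G]$.*

*Proof.* We have $\partial_tE_n=\mathcal LE_n+c_nE_n$, where the $c_n$ are uniformly bounded and converge locally uniformly to $f_u(x,w)$. The solution of this equation with datum $G_n$ lies below $E_n$. By parabolic estimates and uniqueness in the class of exponential growth, it converges locally uniformly to $Z$ for $t>-S$. ∎

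**Lemma 4.3.** *Let $w$ be a time shift of $\phi_p$, with $w\le Ce^{4\mu(t-p\cdot x)}$. The following bounds hold with constants independent of $S\ge1$.*

*(a) $P_S[b_p]+P_S[(1+|t-p\cdot x|)w_t]\le C$.*

*(b) If $H$ is convex and $H(r)\le1$, then $P_S[(t-r\cdot x)w_t]\le C$.*

Part (b) is needed only for Theorem 3 and Corollary 4.

*Proof.* (a) Let $\mathcal M=\partial_t-\mathcal L-f_u(x,w)$. Outside some strip $|t-p\cdot x|\le C$ we have $f_u(x,w)\le0$. The strip is compact modulo the translations $(p\cdot k,k)$. On it, $b_p$ is bounded and $w_t$ has a positive lower bound. Hence $\mathcal Mb_p\ge\frac\mu2b_p-C_1w_t$ everywhere. It follows that
$$Y=e^{-\mu(t+S)/2}b_p+\frac{2C_1}{\mu}\big(1-e^{-\mu(t+S)/2}\big)w_t$$
satisfies $\mathcal MY\ge0$. So $P_S[b_p]\le Y(0,\xi)\le C$. Finally, $(1+|t-p\cdot x|)w_t\le Cb_p$ by (2.1) and (4.1).

(b) Let $\nu_n=1/n$ and $p_n=(p+\nu_nr)/H(p+\nu_nr)\in\Sigma$. By convexity and homogeneity of $H$,
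$$\frac{p_n-p}{\nu_n}\to r-\beta p,\qquad\text{where }\ \beta=\lim_{n\to\infty}\frac{H(p+\nu_nr)-1}{\nu_n}\le H(r)\le1.$$
Consider
$$D_s(t,x)=\phi_{p_n}\big(t+s+(p_n-p)\cdot x,x\big)+\nu_nb_p-w.$$
It is invariant under the translations $(p\cdot k,k)$. Outside a strip that depends on $n$ but not on $s$, we have $\nu_nb_p>w$. So $D_s>0$ everywhere for large $s$. For large $n$ and very negative $s$, $D_s$ is negative somewhere. Hence there is $s_n$ such that $D_{s_n}\ge0$, with equality at some $(t_n,x_n)$. We may take $x_n\in[0,1]^N$.

Put $v_n=\phi_{p_n}(\cdot+s_n+(p_n-p)\cdot x_n,\cdot)$ and $\ell_n=(p_n-p)\cdot(x-x_n)$. Then
$$v_n(t+\ell_n,x)\ge w-\nu_nb_p,\quad\text{with equality at }(t_n,x_n).$$
At a fixed large time this gives $v_n\ge1-\delta$ on $\overline B_1(x_n)$, and $v_n$ increases in time. So Lemma 4.1 shows that $t_n$ is bounded. Move the contact points by one fixed translation $(p\cdot k,k)$, and redefine $v_n,\ell_n$ accordingly. We may then assume that $t_n\ge1$ and $(t_n,x_n)\to(t_\infty,x_\infty)$.

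Any limit of $v_n$ lies above $w$ and touches it, so $v_n\to w$. Moreover,
$$E_n:=\frac{v_n-w}{\nu_n}\ge\frac{v_n(t,x)-v_n(t+\ell_n,x)}{\nu_n}-b_p\ \longrightarrow\ (\beta p-r)\cdot(x-x_\infty)\,w_t-b_p.$$
Thus $E_n$ is locally bounded below, uniformly in $n$, and $E_n(t_n,x_n)<0$.

Let $Z_n$ solve the same linear equation as $E_n$, with $Z_n(-1,\cdot)=1$. Harnack's inequality for $E_n+CZ_n$, on a fixed large cylinder, gives $E_n(0,\xi)\le C$. By Lemma 4.2 and part (a), $P_S[(\beta p-r)\cdot x\,w_t]\le C$. For $t\le0$ we have
$$t-r\cdot x\le\beta(t-p\cdot x)+(\beta p-r)\cdot x.$$
Another use of (a) finishes the proof. ∎

## 5. A maximum principle for dilations

**Proposition 5.1.** *Let $u$ be admissible, $\varepsilon\in(0,1)$ and $\Lambda\ge0$. If $\Lambda>0$, assume that $H$ is convex. Then there are $\lambda_0,C_*>0$ with the following property. Let $0<\lambda\le\lambda_0$ and $y\in\mathbb R^N$. Let $\psi\in C^2(\mathbb R^N)$ satisfy $H(\nabla\psi)\le1$ and $|D^2\psi|\le\lambda_0$. Then the function*
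$$Q(x)=T\big(x-\lambda(x-y)\big)-(1-\lambda+\varepsilon\lambda)T(x)-\Lambda\lambda\big(T(x)-\psi(x)\big)$$
*satisfies $\sup_{\mathbb R^N}Q\le\sup_UQ+C_*$.*

The essential point is that $C_*$ does not depend on $\lambda$. Theorem 1 uses only $\Lambda=0$.

*Proof.* Let $n$ be a large integer. Take any $\lambda,y,\psi$ as in the statement with $\lambda_0=1/n$, such that $m=\sup_UQ<\infty$. Take also $0<\iota\le\lambda/n$. Constants $C$ below are independent of $n,\lambda,y,\psi,\iota$.

Let $b=b_T$ and $\nu(t)=\lambda+\frac1ne^{-t/n}$. For $k\in\mathbb Z^N$ write $\zeta=k+\lambda(x-y)$, and define
$$\theta_k(t,x)=m+B_n+g_n(\zeta)-\lambda t+\Lambda\lambda\big(t-\psi(x)\big)+\varepsilon\int_0^t\nu+\iota|x|,$$
$$D(t,x,k)=u\big(t+\theta_k(t,x),x+k\big)+\nu(t)b(t,x)-u(t,x)\qquad(t\ge2).$$
The large constant $B_n$ will depend on $n$ but not on $\lambda,y,\psi,\iota$. In this proof, $u(s,\cdot)$ means $u(2,\cdot)$ when $s<2$. We have
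$$\lambda\le\nu\le2/n,\qquad|\nu'|\le\nu/n,\qquad|\partial_t\theta_k|\le C\nu,\qquad\operatorname{Lip}_x\theta_k\le C\lambda. \tag{5.1}$$

**Claim.** *For some large $n$, we have $D>0$ everywhere, for all choices of $\lambda,y,\psi,\iota$.*

**Step 1: preliminary bounds.** Let $x\in U$. From $m\ge Q(x)$, $T(x)\le C$ and $g_n(\zeta)\ge2K|\zeta|$ we get
$$\theta_k(0,x)\ge T(x+k)+B_n+K|\zeta|+\iota|x|-C.$$
For general $x$, let $\bar x$ be a nearest point of $U$. By (3.3), $|x-\bar x|\le CT(x)$. So (5.1) gives, for large $n$,
$$t+\theta_k(t,x)\ge\tfrac t2+T(\bar x+k)+B_n+K|\zeta|+\iota|x|-C-C\lambda T(x). \tag{5.2}$$

Suppose that $D(t,x,k)\le0$. Then $\nu b\le u$, so (3.4) gives $T(x)\le t+C\log(1/\nu(t))$. Hence $\nu b\ge\nu^C$, and $u(t+\theta_k,x+k)\le1-\nu(t)^C$. By (3.4), $t+\theta_k-T(x+k)$ is bounded above in terms of $\nu(t)$ alone. Also $T(x+k)\le T(\bar x+k)+CT(x)$, and $\lambda\log(1/\nu)\le1$. Combining these bounds with (5.2), we find that $D(t,x,k)\le0$ implies
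$$B_n+K|\zeta|+\iota|x|\le Ct+M(\nu(t))\qquad\text{and}\qquad t+\theta_k(t,x)\ge\tfrac t4-C. \tag{5.3}$$
Here $M$ is a nonincreasing function independent of all the parameters.

For $t\le n$ we have $\nu(t)\ge1/(3n)$. By (5.3), we can fix $B_n\ge n$ so large that $D>0$ for $2\le t\le n$. Again by (5.3), the set $\{D\le0,\ t\le t^*\}$ is compact for each $t^*$.

Fix $L\ge0$ such that $u(T(x)+L,x)\ge1-\eta/2$ for all $x$. At $t=T(x)+L$ and for large $n$, we have $\nu b\le\eta/2$, and $t+\theta_k\ge2$ by (5.2). Therefore
$$t=T(x)+L\ \text{ and }\ D(t,x,k)\ge0\quad\Longrightarrow\quad T(x+k)\le t+\theta_k(t,x). \tag{5.4}$$

The Claim implies the proposition. Take $k=-\lfloor\lambda(x-y)\rfloor$ in (5.4), so that $|\zeta|\le\sqrt N$. Use $\int_0^t\nu\le\lambda t+1$ and let $\iota\to0$. This gives $Q(x)\le m+B_n+2Kn+C$.

**Step 2: first contact occurs in the transition zone.** Suppose the Claim is false. Then for each large $n$ there are parameters and a first contact point $(t_n,x_n,k_n)$. That is, $t_n>n$, $D\ge0$ for $2\le t\le t_n$, and $D(t_n,x_n,k_n)=0$. We suppress the index $n$ on the parameters. Put
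$$\nu_n=\nu(t_n),\quad\tau_n=\theta_{k_n}(t_n,x_n),\quad\ell_n=\theta_{k_n}-\tau_n,\quad v_n(t,x)=u(t+\tau_n,x+k_n).$$
By (5.3), $t_n+\tau_n\to\infty$. We have
$$v_n(t+\ell_n(t,x),x)\ge u-\nu(t)b\quad(2\le t\le t_n),\qquad\text{with equality at }(t_n,x_n). \tag{5.5}$$

Suppose that $t_n-T(x_n)\to+\infty$ along a subsequence. Apply (5.4) at $x_n$, and use $\partial_t(t+\theta_k)\ge1/2$. This gives
$$t_n+\tau_n-T(x_n+k_n)\ge\tfrac12\big(t_n-T(x_n)-L\big)\to\infty.$$
Then $v_n\to1$ uniformly on $\mathcal C_n$, which contradicts Lemma 4.1(ii). Lemma 4.1(i) excludes the limit $-\infty$. So $t_n-T(x_n)$ is bounded.

**Step 3: the profile at contact is a pulsating front.** Translate by $(t_n,\lfloor x_n\rfloor)$. Along a subsequence, the translates of $u$, $v_n$ and $b$ converge locally uniformly to functions $w$, $\tilde w$ and $b_\infty$. We may also assume that
$$x_n-\lfloor x_n\rfloor\to\xi,\qquad\nabla g_n\big(k_n+\lambda(x_n-y)\big)\to p,\qquad\nabla\psi(x_n)\to r,\qquad\lambda/\nu_n\to\kappa\in[0,1].$$
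In particular $H(r)\le1$.

Fix $j\in\mathbb Z^N$. Since $|D^2g_n|\le C/n$, we have $\theta_{k_n+j}-\tau_n\to p\cdot j$ at bounded distance from $(t_n,x_n)$. The inequality $D(\cdot,\cdot,k_n+j)\ge0$ therefore yields
$$w(t,x)\le\tilde w(t+p\cdot j,x+j).$$
This holds for $t\le0$, and then for all $t$ by comparison. For $j=0$ there is equality at $(0,\xi)$, so $\tilde w=w$. Using both $j$ and $-j$, we see that $w$ has the invariance (1.2).

By (3.4) and Step 2, on the unit cell we have $w\le Ce^{4\mu t}$, and $w\to1$ as $t\to\infty$. By invariance,
$$w\le Ce^{4\mu(t-p\cdot x)},\qquad w\to1\ \text{ uniformly as }t-p\cdot x\to\infty.$$
Lemma 2.4(b) gives $p\ne0$. So $w$ is a pulsating front with direction $p/|p|$ and speed $1/|p|$. By (F1), $p\in\Sigma$ and $w$ is a time shift of $\phi_p$.

Since $w(p\cdot x-C,x)<1/2$, (3.4) gives $\liminf\,[T(\lfloor x_n\rfloor+x)-t_n]\ge p\cdot x-C$. Hence $b_\infty\le Cb_p$.

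**Step 4: contradiction.** We work in the translated coordinates. By (5.1) and the bounds on $D^2g_n$, $D^2\psi$ and $\iota$, we have locally uniformly
$$\frac{\ell_n}{\nu_n}\to\ell(t,x):=\varepsilon t-\kappa\big(t-p\cdot(x-\xi)\big)+\kappa\Lambda\big(t-r\cdot(x-\xi)\big).$$
Fix $S\ge1$. At time $-S$ we have $|\ell_n|\le C_S\nu_n(1+|x|)$ and $b\le Ce^{C|x|}$. At that time, (5.5) gives
$$E_n:=\frac{v_n-u}{\nu_n}\ge\frac{v_n(t,x)-v_n(t+\ell_n,x)}{\nu_n}-(1+o(1))b\ \longrightarrow\ -\ell\,w_t-b_\infty.$$
At the contact point, $E_n=-b<0$. Lemmas 4.2 and 4.3 now give
$$0\ge P_S[-\ell\,w_t-b_\infty]\ge\varepsilon S\,w_t(0,\xi)-C,$$
where $C$ is independent of $S$. Since $w_t(0,\xi)>0$, this is false for large $S$. The Claim follows. ∎

## 6. Identification of the profiles

**Lemma 6.1.** *Let $u$ be admissible, let $w$ be a nontrivial profile (1.3), and let $z\in\partial W$. Suppose that for each $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $x\in\mathbb R^N$ and $s>0$,*
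$$\limsup_{n\to\infty}\,[T(k_n+x-sz)-T(k_n+x)]\le-(1-\varepsilon)s+C_\varepsilon. \tag{6.1}$$
*Then $w$ satisfies the conclusions of Theorem 1(b). If $\Sigma(z)=\{p\}$, then $w$ is a time shift of $\phi_p$.*

*Proof.* Since $w$ is nontrivial, (3.4) shows that $T(k_n)-t_n$ is bounded. Let
$$h(x)=\limsup_{n\to\infty}\,[T(k_n+x)-t_n].$$
Then (3.2) and (3.4) hold with $(w,h)$ in place of $(u,T)$. By (6.1), $h(x-sz)\le h(x)-(1-\varepsilon)s+C_\varepsilon$.

Fix $k\in\mathbb Z^N$. For $i\in\mathbb N$ and $s>0$, go from $x$ to $x+ik$ by way of $x-isz$. This gives
$$h(x+ik)-h(x)\le i\big[\gamma(k+sz)-s+\varepsilon(s+|k+sz|)\big]+2C_\varepsilon.$$
Divide by $i$. Let $i\to\infty$, then $\varepsilon\to0$, then $s\to\infty$. We obtain
$$\limsup_{i\to\infty}\ \frac1i\sup_x\,[h(x+ik)-h(x)]\le\gamma_z(k). \tag{6.2}$$

Apply Lemma 2.3 to $w_1=w$ and $w_2=w(\cdot,\cdot+k)$. The limit $\bar w$ satisfies $\bar w(t+\sigma,x+k)=\bar w(t,x)$. So $\bar w(i\sigma,\xi+ik)\in[\delta,1-\delta]$ for every $i\ge0$.

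Hence, for each $i$, there are points $(t,x)$ and $(t+i\sigma,x+ik)$ at both of which $w\in[\delta/2,1-\delta/2]$. On the set where $w$ takes such values, $|t-h(x)|\le C$. Therefore
$$i\sigma\le\sup_x\,[h(x+ik)-h(x)]+2C.$$
By (6.2), $\sigma\le\gamma_z(k)$. This proves (1.5).

If $\Sigma(z)=\{p\}$, then (1.5) for $\pm k$ gives the invariance (1.2). Also $w\to0$ as $t\to-\infty$ and $w\to1$ as $t\to+\infty$, locally uniformly in $x$. By (F1), $w$ is a time shift of $\phi_p$.

In general, $\gamma_z(k)=s+\gamma_z(k-sz)\le s+K|k-sz|$ for all $s\in\mathbb R$. Apply (1.5) with $\pm k$ and use the bound on $w_t$. This gives $|w(t+s,x+k)-w(t,x)|\le C|k-sz|$. Together with the bound on $\nabla w$, it yields
$$|w(t',x')-w(t,x)|\le C\operatorname{dist}(x'-x,\mathbb Z^N)+C\big|(x'-t'z)-(x-tz)\big|.$$
So $w$ is a Lipschitz function of $(x\bmod\mathbb Z^N,\ x-tz)$. Any Lipschitz extension of this function to $\mathbb T^N\times\mathbb R^N$ serves as $\Psi$. ∎

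### Proof of Theorem 1

Let $U$ be a closed ball centred at $0$ that contains the support of $u_0$. By (3.2), (3.3) and (F3),
$$T(x)=\gamma(x)+o(|x|)\qquad\text{as }|x|\to\infty. \tag{6.3}$$

**(a) and (b).** Apply Proposition 5.1 with $\Lambda=0$, $y=0$ and $\psi=0$. Since $\sup_UQ\le\sup_UT$, we get
$$T((1-\lambda)x)\le(1-\lambda+\varepsilon\lambda)T(x)+C_\varepsilon\qquad(0<\lambda\le\lambda_0).$$
Use this at the point $k_n+x$, with $\lambda=s/\gamma(k_n)$. Then $\lambda(k_n+x)\to sz$, and $\lambda T(k_n+x)\to s$ by (6.3). Since $T$ is coarsely Lipschitz, (6.1) holds, and Lemma 6.1 applies.

For the converse in (a), take $k_n=\lfloor nz\rfloor$ and $t_n=T(k_n)$. This produces a nontrivial profile in direction $z$, and all its time shifts are also profiles in that direction.

**(c).** Since $u$ is invading, every nontrivial profile has a direction. So (1.4) follows from (a).

Put $p(x)=\nabla\gamma(x)\in\Sigma$. This map is continuous for $x\ne0$, and $p(x)\cdot x=\gamma(x)$. Define $\tau(x)$ by
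$$\phi_{p(x)}(T(x)-\tau(x),x)=1-\eta.$$
By (F1), the limits of $\phi_p$ as $t-p\cdot x\to\pm\infty$ are uniform in $p$. So $T-\tau-\gamma$ is bounded, and $\tau=o(|x|)$ by (6.3).

Suppose the asserted convergence fails along $(t_n,x_n)$ with $t_n\to\infty$. Then $t_n-T(x_n)$ is bounded, since otherwise both terms tend to the same constant along a subsequence. Hence $|x_n|\to\infty$. We may assume that $x_n/\gamma(x_n)\to z$ and $x_n-\lfloor x_n\rfloor\to\xi$. By (a) and (F1), the functions
$$t\mapsto u(T(x_n)+t,x_n),\qquad t\mapsto\phi_{p(x_n)}(T(x_n)+t-\tau(x_n),x_n)$$
converge locally uniformly to time shifts of the strictly increasing function $\phi_{p(z)}(\cdot,\xi)$. Both limits equal $1-\eta$ at $t=0$, so they coincide. This is a contradiction.

**(d).** Take $p\in\partial(\operatorname{conv}\Sigma)\setminus\Sigma$. Then $p\cdot x\le\gamma(x)$ for all $x$, with equality at some $z\in\partial W$. By (6.3), $|T-\gamma|\le|x|/n^2+C_n$. Let $R_n=n^2(2C_n+1)$, and let $x_n$ come within $1$ of the infimum of
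$$T(x)-p\cdot x+|x-R_nz|/n.$$
Comparison with the value at $R_nz$ gives $|x_n-R_nz|=O(R_n/n)$. So $|x_n|\to\infty$. Moreover,
$$T(x_n+x)\ge T(x_n)+p\cdot x-|x|/n-1.$$
The profile $w$ along $(T(x_n),\lfloor x_n\rfloor)$ is nontrivial, and $w\le Ce^{4\mu(t-p\cdot x)}$ by (3.4). If $w$ were a time shift of $\phi_{p'}$, then $(p'-p)\cdot x$ would be bounded below. This would force $p=p'\in\Sigma$, a contradiction. ∎

### Proof of Theorem 3

Since $T(k_n)-t_n$ is bounded, (3.2) gives $R_n\to\infty$. It also gives $\limsup T(k_n+x)/R_n\le1$ for each $x$.

Fix $\varepsilon\in(0,1)$. In case (i), put $\Lambda=1$. In case (ii), there is $\Lambda\ge1$ such that, for large $n$,
$$K|x-y_n|\le\varepsilon R_n+\Lambda\big(\gamma(k_n-x)-R_n\big)\qquad\text{for all }x\in U. \tag{6.4}$$
Indeed, (ii) provides $\varepsilon'>0$ such that, for large $n$, $K|x-y_n|\le\varepsilon R_n$ whenever $x\in U$ and $\gamma(k_n-x)\le(1+\varepsilon')R_n$. For the remaining $x\in U$,
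$$|x-y_n|\le C\big(\gamma(k_n-x)+R_n\big)\le C(1+2/\varepsilon')\big(\gamma(k_n-x)-R_n\big).$$

Take $\lambda_0$ from Proposition 5.1. Let $\hat\gamma$ be an even mollification of $\gamma$, at a scale so large that $|D^2\hat\gamma|\le\lambda_0$. Then $\gamma\le\hat\gamma\le\gamma+C_\varepsilon$, and $\nabla\hat\gamma\in\operatorname{conv}\Sigma=\{H\le1\}$. For fixed $s>0$ and large $n$, apply the proposition with
$$y=y_n,\qquad\lambda=s/R_n,\qquad\psi(x)=R_n-\hat\gamma(k_n-x).$$
For $x\in U$ we have
$$Q(x)\le T\big(x-\lambda(x-y_n)\big)-\Lambda\lambda\big(\gamma(k_n-x)-R_n\big)\le C+\varepsilon s.$$
In case (i), the last inequality holds because $x-\lambda(x-y_n)\in U$. In case (ii), it follows from (6.4) and the coarse Lipschitz bound for $T$.

Therefore, at $x'=k_n+x$,
$$T\big(x'-\lambda(x'-y_n)\big)-T(x')\le(\Lambda-1+\varepsilon)\lambda T(x')-\Lambda\lambda\psi(x')+\varepsilon s+C_\varepsilon.$$
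As $n\to\infty$, we have $\lambda(x'-y_n)\to sz$, $\lambda\psi(x')\to s$ and $\limsup\lambda T(x')\le s$. This gives (6.1) with $2\varepsilon$ in place of $\varepsilon$. Lemma 6.1 finishes the proof. ∎

### Proof of Corollary 4

Planar fronts give (H2), with $H(p)=c|p|$ and $\gamma(x)=|x|/c$. By (F2) and translation invariance, $u$ is admissible with respect to $\overline U$.

Consider a nontrivial profile, and put $d_n=|k_n-y_n|\to\infty$. By (1.6), uniformly for $y\in\overline U$,
$$|k_n-y|^2\ge d_n^2+|y-y_n|^2-o(1)\,d_n|y-y_n|.$$
So $|k_n-y_n'|/d_n\to1$ implies $|y_n'-y_n|=o(d_n)$. This is condition (ii) of Theorem 3. Every $z\in\partial W$ is regular, so the profile is a planar front. ∎
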